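\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title[A space isomorphic to all of its block subspaces]{A Banach space other than $c_0$ and $\ell^p$ that is isomorphic to all of its block subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive space $X$ of mixed Tsirelson type, with a $1$-subsymmetric basis, such that
\begin{enumerate}
\item every block subspace of $X$ is isomorphic to $X$, with a uniform constant,
\item every closed infinite dimensional subspace of $X$ contains a copy of $X$ that is complemented in $X$,
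\item $X$ is arbitrarily distortable and contains neither $c_0$ nor any $\ell^p$.
\end{enumerate}
This answers the block homogeneity problem in the negative. Thus Zippin's characterization of $c_0$ and $\ell^p$ fails if equivalence of block sequences is replaced by isomorphism of their closed spans.
\end{abstract}
\maketitle

\section{Introduction}

Several theorems single out the classical sequence spaces by a homogeneity condition. Zippin \cite{Z} proved that a normalized basis that is equivalent to all of its normalized block sequences is equivalent to the unit vector basis of $c_0$ or of some $\ell^p$. For unconditional bases, equivalence up to a permutation is enough \cite{BCLT}. Gowers \cite{G} and Komorowski and Tomczak-Jaegermann \cite{KT} solved Banach's homogeneous space problem by showing that only $\ell^2$ is isomorphic to all of its closed infinite dimensional subspaces. Between these results lies the {\em block homogeneity problem}, for which we refer to Ferenczi and Rosendal \cite{FR1,FR2}: if a space with a basis is isomorphic to all of its block subspaces, must it be isomorphic to $c_0$ or to some $\ell^p$? To our knowledge the problem has remained open.

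Spaces of Tsirelson type satisfy weaker conditions of this kind. In Tsirelson's space, every normalized block sequence is equivalent to a subsequence of the basis \cite{CJT}, but different subsequences may span nonisomorphic spaces. For the mixed Tsirelson spaces of \cite{AD}, Leung and Tang \cite{LT} studied when every block subspace contains a copy of a subsequence of the basis, and tied this property to $\ell^1$-spreading models and to arbitrary distortion. The closest earlier result concerns Schlumprecht's space \cite{S}, every block subspace of which contains a complemented copy of the whole space \cite{AS}. In the present paper we construct a space in which every block subspace contains a complemented copy of {\em every other block subspace}. Pe\l czy\'nski's decomposition method then shows that all block subspaces are isomorphic (Theorem \ref{main}).

Here is the idea. We list all possible shapes $v_1,v_2,\dots$ of a finitely supported vector, as in the construction of a universal basis \cite{P}. To each $v_j$ we attach a seminorm $\Phi_j$, and we arrange that replacing disjoint segments $x$ of a vector by $\Phi_j(x)v_j$ is a bounded operation. This yields the projections. The work lies in finding, in each block subspace, a vector that is seen by $\Phi_j$ and that is no larger than $v_j$ {\em whatever is placed on either side of it}. Several ingredients are borrowed. Sums of rapidly increasing sequences come from \cite{S,GM}, and the search for $\ell^1$-averages goes back to James \cite{J}. The $\ell^2$-sum over the weights is due to Odell and Schlumprecht \cite{OS}. Implicit norms built from $\ell^p$-sums with several exponents occur in \cite{BFM}. Spaces all of whose subspaces are universal at the level of finite block sequences, or of spreading models, were constructed in \cite{OS} and \cite{AM}.

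Scalars are real, and block subspaces are infinite dimensional. For $x\in c_{00}$ and $E\subseteq\N$, we write $Ex$ for the restriction of $x$ to $E$. Call a seminorm $\rho$ on $c_{00}$ {\em subsymmetric} if $\rho(x)\le\rho(y)$ whenever $|x|\le|y|$, and $\rho(x)$ depends only on the ordered string of nonzero coordinates of $x$. When evaluating such seminorms we identify vectors with strings. The concatenation of $z$, $w$ and $z'$, in this order, is denoted by $(z,w,z')$. We say that $\rho$ has a {\em lower $p$-estimate} if $\sum\rho(E_ix)^p\le\rho(x)^p$ for all pairwise disjoint intervals $E_i$.

The construction depends on numbers $\theta_l,\ep_l,\delta_l$ ($l\ge0$) and $\kappa_j,d_j$ ($j\ge1$). Put
\begin{gather*}
m_1=1,\qquad m_{j+1}=m_j+d_j+2,\qquad L_j=\{m_j+1,\dots,m_j+d_j\},\\
\gamma_l=e^{-\ep_l},\qquad 1/p_l=1-\delta_l .
\end{gather*}
Form the list $\theta_0,\ep_0,\delta_0,\theta_1,\ep_1,\delta_1,\dots$, and insert $\kappa_j,1/d_j$ immediately before $\theta_{m_j}$ for each $j$. The terms of the list are reciprocals of integers and decrease from $\theta_0=1/10$. {\em Each term is chosen sufficiently small in terms of the preceding ones.} All conditions imposed on the parameters below are of this form, and the thresholds never depend on later terms. In particular, we assume that
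\begin{gather*}
\sum_{q\ge l}\theta_q\le2\theta_l,\qquad \sum_{q>l}q^2\theta_q\le\delta_l,\qquad j^2\kappa_j\le\delta_{m_j-1},\qquad jd_j\sum_{l\in L_j}\theta_l\le1,\\
\gamma_l\le\gamma_{l+1}^4,\qquad 3^{\delta_l}(1+\delta_l)\le\gamma_l^{-1},\qquad \delta_l/\ep_l\to0 .
\end{gather*}
Let $(v_j)$ be a sequence of finite strings of positive rationals with sum $1$, in which every such string occurs infinitely often and $v_j$ has length at most $j$. Thus $\|v_j\|_{\ell^1}=1$ and $\|v_j\|_{c_0}\ge1/j$. For a nonnegative function $\psi$ on the subsets of $L_j$, set
\[
\langle\psi\rangle_j=\max\Bigl(1+\frac1{d_j}\sum_i|R_i|\Bigr)^{-1}\Bigl(\sum_i\psi(R_i)^2\Bigr)^{1/2},
\]
where the maximum is over all families $(R_i)$ of pairwise disjoint nonempty subsets of $L_j$. This quantity is monotone and subadditive in $\psi$.

Suppose that $(V_l)_{l\ge0}$ are subsymmetric norms with $\|\cdot\|_{c_0}\le V_l\le\|\cdot\|_{\ell^1}$. We define subsymmetric seminorms $\vp^r_R$ ($R\subseteq L_j$) and $\Phi^r_j$ by induction on $r\ge0$, for all $j$ at once. Let
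\[
\vp^0_R(x)=\kappa_j\sup\sum_{l\in R}\theta_lV_l(E_lx),\qquad
\Phi^r_j(x)=\langle R\mapsto\vp^r_R(x)\rangle_j ,
\]
where the sup is over all pairwise disjoint intervals $E_l$. A {\em substitution} $T$ of {\em grade} $s$ is given by finitely many pairwise disjoint finite intervals $I_a$ and {\em distinct} indices $k_a\in\N$. The vector $Tx$ is obtained from $|x|$ by replacing the segment on each $I_a$ with the {\em output} $\Phi^s_{k_a}(I_ax)v_{k_a}$, and keeping the other coordinates in their order. We say that $T$ is {\em above} $l$ if $m_{k_a}>l$ for all $a$. The empty substitution is allowed. For $r\ge1$, let
\[
\vp^r_R(x)=\sup\{\vp_R^{r-s-1}(Tx): 0\le s<r,\ T\text{ is of grade $s$ and above $m_j$}\}.
\]
By induction, $\|Tx\|_{\ell^1}\le\|x\|_{\ell^1}$ and
\begin{equation}\label{l1}
\vp^r_R(x)\le\kappa_j\sum_{l\in R}\theta_l\|x\|_{\ell^1}\le\frac{\kappa_j}{jd_j}\|x\|_{\ell^1},\qquad \Phi^r_j(x)\le\kappa_j\|x\|_{\ell^1}.
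\end{equation}
Finally, put
\begin{gather*}
B_l(x)=\Bigl(\sum_{q>l}\theta_q^2V_q(x)^2\Bigr)^{1/2},\qquad
H_l(x)=\sup_{m_j>l,\ r\ge0}\gamma_l^r\,\Phi^r_j(x)V_l(v_j),\\
N_l(x)=\max\{\|x\|_{c_0},B_l(x),H_l(x)\}.
\end{gather*}
We require that
\begin{equation}\label{implicit}
V_l(x)=\sup\Bigl(\sum_iN_l(E_ix)^{p_l}\Bigr)^{1/p_l},\qquad l\ge0,
\end{equation}
where the sup is over all finite families of pairwise disjoint intervals. The sequences $(V_l)$ of subsymmetric norms between $\|\cdot\|_{c_0}$ and $\|\cdot\|_{\ell^1}$ form a complete lattice, and the right hand side of (\ref{implicit}) defines an order preserving map of this lattice into itself. By the Knaster--Tarski theorem, (\ref{implicit}) has a solution. {\em We fix a solution, write $\|\cdot\|=V_0$, and let $X$ be the completion of $(c_{00},\|\cdot\|)$.} Observe that $N_l\le V_l$ and that $V_l$ has a lower $p_l$-estimate.

\section{Technical preliminaries}

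We begin by showing that substitutions increase the norms only slightly.

\begin{lemma}\label{closure}
Let $T$ be a substitution of grade $s$ above $l$, let $x\in c_{00}$, and put $t=\gamma_l^{-s}H_l(x)$. Then
\begin{enumerate}
\item[(a)] $\|Tx\|_{c_0}\le\max\{\|x\|_{c_0},t\}$,
\item[(b)] $\Phi^r_j(Tx)\le\Phi_j^{r+s+1}(x)+j^2\kappa_jt$ for all $j$ and $r$,
\item[(c)] $H_l(Tx)\le\gamma_l^{-s-1}H_l(x)+\delta_lt$ and $B_l(Tx)\le\gamma_l^{-s-1}B_l(x)+\delta_lt$,
\item[(d)] $V_l(Tx)\le\gamma_l^{-2(s+1)}V_l(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every output has $V_l$-norm at most $t$, which gives (a). It follows that an output with index $k$ has $\ell^1$-norm at most $kt$. As the indices are distinct, the outputs with index at most $j$ have total $\ell^1$-norm at most $j^2t$. The rest of $Tx$ has the form $T'x'$, where $|x'|\le|x|$ and $T'$ is of grade $s$ with all indices greater than $j$. Together with (\ref{l1}), this gives (b), and hence the first half of (c).

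We prove the remaining statements for all $x$ with $|\supp x|\le n$, by downward induction on $l$. For all large $l$, (d) holds because
\[
V_l(Tx)\le\|x\|_{\ell^1}\le n^{\delta_l}V_l(x)\le\gamma_l^{-1}V_l(x).
\]
Assume (d) for all levels $q>l$. Splitting off the outputs with index at most $q$, we get
\[
V_q(Tx)\le\gamma_q^{-2(s+1)}V_q(x)+q^2t\le\gamma_l^{-s-1}V_q(x)+q^2t .
\]
This proves the second half of (c). Therefore
\begin{equation}\label{Nclosure}
N_l(Tx)\le(1+\delta_l)\gamma_l^{-s-1}N_l(x).
\end{equation}
Now consider pairwise disjoint intervals in $Tx$. Cut each into at most three parts, namely at most two proper portions of outputs, and a middle part made up of whole outputs and unchanged coordinates. The $\ell^{p_l}$-sum of the $N_l$-norms before cutting is at most $3^{\delta_l}$ times the sum after cutting. A middle part is the image of some $Ex$, with $E$ an interval, under a substitution, so (\ref{Nclosure}) applies to it. The portions of the $a$-th output have $\ell^{p_l}$-sum at most
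\[
\Phi^s_{k_a}(I_ax)V_l(v_{k_a})\le\gamma_l^{-s}N_l(I_ax).
\]
The intervals $E$, and the intervals $I_a$ whose outputs are cut, are pairwise disjoint. Hence $V_l(Tx)\le3^{\delta_l}(1+\delta_l)\gamma_l^{-s-1}V_l(x)$, and (d) follows.
\end{proof}

A substitution above $m_j$ is above every $l\in L_j$. Thus (d) and induction on $r$ yield
\begin{equation}\label{slots}
\vp^r_R(x)\le\gamma_{m_j}^{-2r}\kappa_j\sum_{l\in R}\theta_lV_l(x),\qquad R\subseteq L_j .
\end{equation}
In particular,
\begin{equation}\label{slots2}
\gamma_l^r\Phi^r_j(x)\le\kappa_j\sum_{q\in L_j}\theta_qV_q(x)\qquad\text{if } l<m_j .
\end{equation}

\begin{lemma}\label{compare}
Let $l\le q$.
\begin{enumerate}
\item[(a)] If $\max L_k\le q$ for every $k$ with $l<m_k\le q$, then $V_l\le2V_q$.
\item[(b)] If $q=m_j$, then $V_l\le d_jV_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C=2$ in (a) and $C=d_j$ in (b). We use induction on $n=|\supp x|$ and, for fixed $n$, downward induction on $l$ starting from $q$. Since $V_q$ has a lower $p_l$-estimate, it is enough to show that $N_l(x)\le CV_q(x)$. First,
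\[
B_l(x)\le B_q(x)+\sum_{l<l'\le q}\theta_{l'}V_{l'}(x)\le(1+C/2)V_q(x)\le CV_q(x).
\]
Next consider a term $\gamma_l^r\Phi^r_k(x)V_l(v_k)$ of $H_l(x)$. If $k\ge n$, it is at most $\|x\|_{c_0}$ by (\ref{l1}). If $k<n$ and $m_k>q$, then $V_l(v_k)\le CV_q(v_k)$ by induction, so the term is at most $CH_q(x)$. If $\max L_k\le q$, it is at most $CV_q(x)$ by (\ref{slots2}) and induction. The only other case is $k=j$ in (b), where (\ref{slots2}) gives the bound $\sqrt{d_j}B_q(x)$.
\end{proof}

The next lemma says that a segment of a vector and its surroundings must divide the set $R$ between them, up to two error terms that depend on the segment alone. For nonempty $R\subseteq L_j$, let
\[
\sigma_R(w)=\kappa_j\max_{l\in R}\theta_lV_l(w),\qquad
\tau^r_R(w)=\sup_{k>j,\ 0\le s<r}\Phi^s_k(w)\vp_R^{r-s-1}(v_k),
\]
with $\tau^0_R=0$.

\begin{lemma}\label{separate}
For all $z,w,z'$, all $r\ge0$ and all nonempty $R\subseteq L_j$, there is $R'\subseteq R$ such that
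\[
\vp^r_R(z,w,z')\le\vp^r_{R\setminus R'}(z,z')+\vp^r_{R'}(w)+2r\tau^r_R(w)+2(r+1)^2\gamma_{m_j}^{-2r}\sigma_R(w).
\]
\end{lemma}

\begin{proof}
As $R$ is finite, we may let $R'$ depend on the intervals or the substitution in the sup defining the left hand side. Let $W$ be the interval occupied by $w$. If $r=0$, take $R'=\{l\in R:E_l\subseteq W\}$ and note that at most two other intervals $E_l$ meet $W$.

Let $T$ be of grade $s<r$ and above $m_j$, and put $r'=r-s-1$. At most two intervals of $T$ meet both $W$ and its complement. Apply the triangle inequality to their outputs. We obtain
\[
T(z,w,z')\le(\tilde z,\tilde w,\tilde z')+e .
\]
Here $(\tilde z,\tilde z')$ and $\tilde w$ are the images of $(z,z')$ and of a restriction of $w$ under substitutions of grade $s$ above $m_j$, and $e$ is a sum of at most two vectors of the form $\Phi^s_k(w)v_k$, $k>j$. (If an interval of $T$ contains $W$ properly, then $\tilde w=0$.) Thus $\vp^{r'}_R(e)\le2\tau^r_R(w)$. Apply the inductive hypothesis to $\vp^{r'}_R(\tilde z,\tilde w,\tilde z')$. We have
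\[
\vp^{r'}_{R\setminus R'}(\tilde z,\tilde z')\le\vp^r_{R\setminus R'}(z,z'),\qquad \vp^{r'}_{R'}(\tilde w)\le\vp^r_{R'}(w),
\]
and $\sigma_R(\tilde w)\le\gamma_{m_j}^{-2(s+1)}\sigma_R(w)$. Let $l=\min R$. By (\ref{l1}), $\vp^{n}_R(v_k)\le2\kappa_j\theta_l$ for all $n$ and $k$. Hence Lemma \ref{closure}(b), used at level $l$, gives
\[
\tau^{r'}_R(\tilde w)\le\tau^r_R(w)+\gamma_{m_j}^{-s}\sigma_R(w).
\]
Since $r'+1\le r$ and $r'+(r'+1)^2\le(r+1)^2$, the lemma follows.
\end{proof}

\section{Main results and proofs}

There are two main steps. In Proposition \ref{pure} we find, in any block subspace, vectors on which many of the norms $V_l$ nearly agree. They are the raw material for a vector that imitates $v_j$. Proposition \ref{replace} shows that the imitation works in arbitrary surroundings. For a block sequence $(x_n)$ and a finite set $F$, write $x_F=\sum_{n\in F}x_n$.

\begin{lemma}\label{sublinear}
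For every $r_0$ there is a constant $C$, depending only on $r_0$, with the following property. If $q\ge0$ and $(x_n)$ is a block sequence with $V_q(x_n)\le1$, then after passing to a subsequence,
\[
\Phi^r_j(x_F)\le C\bigl(|F|^{2/3}\sup_n\Phi^r_j(x_n)+\kappa_j|F|\bigr)
\]
for all $r\le r_0$, all $j$ with $m_j>q$, and all finite sets $F$.
\end{lemma}

\begin{proof}
Only indices $j$ with $m_j>q$ and grades $r\le r_0$ are considered. By (\ref{slots}) and diagonalization, we may assume that each sequence $(\vp^r_R(x_n))_n$ converges. Passing to a further subsequence, choose $k_1<k_2<\cdots$ so that $\|x_n\|_{\ell^1}\le k_n$, and so that $\vp^r_R(x_{n'})$ is within $\kappa_j/(2d_j)$ of its limit whenever $n'>n$, $j\le k_n$ and $R\subseteq L_j$. Let $n(j)$ be the least $n$ with $k_n\ge j$. Using (\ref{l1}) for $n<n(j)$, we get
\begin{equation}\label{stable}
\sup_n\vp^r_R(x_n)\le\vp^r_R(x_{n(j)})+\vp^r_R(x_{n(j)+1})+\kappa_j/d_j,\qquad R\subseteq L_j .
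\end{equation}
Put $g^r_j=\sup_n\Phi^r_j(x_n)$ and $\psi^r_h(R)=\sup_{|F|\le2^h}\vp^r_R(x_F)$. It suffices to prove that
\begin{equation}\label{doubling}
\langle\psi^r_h\rangle_j\le C_r(2^{2h/3}g^r_j+2^h\kappa_j)
\end{equation}
for all $j$ and $h\ge 0$, with $C_r$ depending only on $r$. We use induction on $r$. From (\ref{stable}) and $B_q(x_n)\le1$,
\begin{equation}\label{start}
\langle\psi^r_0\rangle_j\le2g^r_j+\kappa_j,\qquad\Bigl(\sum_{l\in L_j}\psi^0_0(\{l\})^2\Bigr)^{1/2}\le3\kappa_j .
\end{equation}
Let $w=x_F$ with $|F|\le2^h$. Then $\sigma_R(w)\le2^h\max_{l\in R}\psi^0_0(\{l\})$. Substituting for the whole of $x_n$ shows that $g^s_k\vp_R^{r-s-1}(v_k)\le\psi^r_0(R)$ when $k>j$ and $s<r$. So the inductive hypothesis and (\ref{l1}) give, for $r\ge1$,
\[
\tau^r_R(w)\le\max_{s<r}C_s\,\bigl(2^{2h/3}\psi^r_0(R)+2^h\kappa_j/d_j\bigr).
\]
A sum of at most $2^{h+1}$ of the $x_n$ is a concatenation of two sums of at most $2^h$. By Lemma \ref{separate}, (\ref{start}) and the estimates for $\sigma_R$ and $\tau^r_R$,
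\[
\psi^r_{h+1}(R)\le\max_{R'\subseteq R}\bigl(\psi^r_h(R\setminus R')+\psi^r_h(R')\bigr)+e_h(R),
\]
where $\langle e_h\rangle_j\le C_r'(2^{2h/3}g^r_j+2^h\kappa_j)$ and $C'_r$ depends only on $r$. Splitting each member of a disjoint family $(R_i)$ in two does not change $\sum|R_i|$. As $(a+b)^2\le2(a^2+b^2)$, we conclude that
\[
\langle\psi^r_{h+1}\rangle_j\le\sqrt2\,\langle\psi^r_h\rangle_j+C'_r(2^{2h/3}g^r_j+2^h\kappa_j).
\]
Since $\sqrt2<2^{2/3}$, this recursion and (\ref{start}) imply (\ref{doubling}).
\end{proof}

\begin{proposition}\label{pure}
Let $q=\max L_J$ for some $J$. Every block subspace contains a finitely supported vector $x$ such that $V_q(x)=1$ and $1/2\le V_l(x)\le2$ for all $l\le q$.
\end{proposition}

\begin{proof}
Note that $m_{J+1}=q+2$, so that $H_q$ and $H_{q+1}$ both involve exactly the indices $j>J$. By Lemma \ref{compare}, $V_q\le2V_{q+1}\le2V_q/\theta_{q+1}$. Hence for $j>J$ and all $x$,
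\[
\gamma_q^r\Phi^r_j(x)V_q(v_j)\le2(\gamma_q/\gamma_{q+1})^rV_{q+1}(x)\le V_q(x)/4\qquad\text{if }r>r_0,
\]
where $r_0$ depends only on parameters that precede $\kappa_{J+1}$. Take a block sequence $(x_n)$ in the given subspace with $V_q(x_n)=1$ that satisfies the conclusion of Lemma \ref{sublinear} for this $r_0$.

Let $M=1/\kappa_{J+1}$, $p=p_q$ and $\alpha=\frac12(1/p_q+1/p_{q+1})$. Choose a nonempty interval $F\subseteq[1,M]$ that maximizes $V_q(x_F)/|F|^\alpha$. Comparison with $[1,M]$ shows that
\[
|F|^{1-\alpha}\ge V_q(x_F)/|F|^\alpha\ge\tfrac12\theta_{q+1}M^{1/p_{q+1}-\alpha}.
\]
By the choice of $\kappa_{J+1}$, we may therefore assume that $|F|$ is as large as we wish in terms of the parameters preceding $\kappa_{J+1}$. For $j>J$ and $r\le r_0$, Lemma \ref{sublinear} now gives
\[
\gamma_q^r\Phi^r_j(x_F)V_q(v_j)\le C(|F|^{2/3}+1)\le|F|^{1/p}/4\le V_q(x_F)/4 .
\]
Thus $H_q(x_F)\le V_q(x_F)/4$.

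We claim that $N_q(x_F)\ge V_q(x_F)/2$. Otherwise, in a sum $\sum N_q(E_ix_F)^p$ that attains $V_q(x_F)^p$, each term is less than half of the total. So some initial group of the intervals accounts for a fraction $a\in[1/4,3/4]$ of the total. Hence there are intervals $F',F''\subseteq F$ with $|F'|+|F''|\le|F|+1$ and
\[
V_q(x_{F'})\ge a^{1/p}V_q(x_F),\qquad V_q(x_{F''})\ge(1-a)^{1/p}V_q(x_F).
\]
The maximality of $F$ gives $a^{1/(p\alpha)}+(1-a)^{1/(p\alpha)}\le1+1/|F|$. As $p\alpha>1$, this is impossible for large $|F|$, and the claim is proved.

Let $x=x_F/V_q(x_F)$. We have shown that $\max\{\|x\|_{c_0},B_q(x)\}\ge1/2$. Therefore $V_l(x)\ge1/2$ for $l\le q$. The upper bound is Lemma \ref{compare}(a).
\end{proof}

\begin{lemma}\label{exact}
Let $l\in L_j$. Every block subspace contains a finitely supported vector $w$ such that
\[
\theta_lV_l(w)=1,\qquad N_l(w)\le\theta_l,\qquad V_q(w)\le4\quad\text{for }m_j\le q<l .
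\]
\end{lemma}

\begin{proof}
Let $M=\theta_{l+1}^{-2}$. Choose successive vectors $x_1,\dots,x_M$ in the subspace by applying Proposition \ref{pure} at levels $q_n=\max L_{J_n}$, where $j\le J_1<\dots<J_M$ increase so quickly that
\[
\Bigl(\kappa_{J_n}+\sum_{q>q_n}\theta_q\Bigr)\|x_1+\dots+x_{n-1}\|_{\ell^1}\le1/M .
\]
Put $x=\sum x_n$ and $q_{M+1}=\infty$. The restrictions of $(\theta_qV_q(x_n))_q$ to $(l,q_n]$, $(q_n,q_{n+1}]$ and $(q_{n+1},\infty)$ have $\ell^2$-norms at most $4\theta_{l+1}$, $1$ and $1/M$ respectively. The middle restrictions are disjoint for different $n$. Thus
\[
B_l(x)\le4M\theta_{l+1}+\sqrt M+1\le6\sqrt M .
\]
Consider a term $\gamma_l^r\Phi^r_k(x)V_l(v_k)$, $k>j$. Each $x_n$ with $J_n\ge k$ contributes at most $\theta_{l+1}$, by (\ref{slots2}). The last $x_n$ with $J_n<k$ contributes at most $V_l(x_n)\le2$. The earlier ones contribute at most $1$ in all, by (\ref{l1}). Hence $H_l(x)\le\sqrt M+3$, and so $N_l(x)\le6\sqrt M$. On the other hand, $V_l(x)\ge M^{1/p_l}/2\ge M^{3/4}/2$. Therefore $w=x/(\theta_lV_l(x))$ satisfies
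\[
N_l(w)\le12\,\theta_{l+1}^{1/2}/\theta_l ,
\]
which is at most $\theta_l$ by the choice of $\theta_{l+1}$. By Lemma \ref{compare}(a), $N_{l-1}\le\theta_lV_l+2N_l$. Writing $b=p_l/p_{l-1}<1$, we deduce from (\ref{implicit}) that
\[
V_{l-1}(w)\le\theta_lV_l(w)+2N_l(w)^{1-b}V_l(w)^b\le2,
\]
again by the choice of $\theta_{l+1}$. One more application of Lemma \ref{compare}(a) completes the proof.
\end{proof}

For the next two propositions, fix $j$ and write $m,d,\kappa,v$ for $m_j,d_j,\kappa_j,v_j$. Let $\beta=\delta_{m-1}/2$ and define
\begin{gather*}
\mu(w)=\kappa\sum_{l\in L_j}\theta_lV_l(w),\qquad\nu(w)=\kappa d\max_{l\in L_j}\theta_lV_l(w),\\
\eta(w)=\max\{\|w\|_{c_0},\ \theta_mV_m(w),\ B_m(w),\ d^{1/\beta}H_m(w)\}^{\beta}\,V_m(w)^{1-\beta}.
\end{gather*}
These functions are homogeneous and increase with $|w|$. Roughly speaking, $\mu(w)$ is the multiple of $v$ that $w$ can imitate, and $\eta(w)$ measures everything else that $w$ can do. We record four facts.
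\begin{enumerate}
\item[(F1)] Each of $\|w\|_{c_0}$, $\theta_mV_m(w)$, $B_m(w)$ and $dH_m(w)$ is at most $\eta(w)$. Also $\mu(w)\le\sqrt d\,V_m(w)$ and, by the choice of $\ep_m$, $3\ep_mdV_m(w)\le\eta(w)$.
\item[(F2)] $\mu$ and $\eta$ have lower $p_l$-estimates for $l<m$. For $\mu$ use Minkowski's inequality, and for $\eta$ use $(1-\beta)p_l\ge p_m$.
\item[(F3)] A substitution of grade $s$ above $m$ increases $\mu$, $\nu$ and $\eta$ by a factor of at most $\gamma_m^{-2(s+1)}$. This follows from Lemma \ref{closure}.
\item[(F4)] For any family of at most $d$ pairwise disjoint intervals $E_i$, the choice of $\delta_m$ and (F1) give
\[
\sum\mu(E_iw)\le d^{\delta_m}\mu(w)\le\gamma_m^{-1}\mu(w)\le\mu(w)+\eta(w).
\]
\end{enumerate}
Call $w$ {\em light} if $\mu(w)+2\nu(w)\le1$. In that case $\nu(w)\le1/2$ and, since $\mu\le\nu$, also $\mu(w)\le1/3$. Restrictions of light vectors are light. For a subsymmetric seminorm $\rho\le\|\cdot\|_{\ell^1}$, put
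\[
\rho[z,z';\lambda]=(1-\lambda)\rho(z,z')+\lambda\rho(z,v,z').
\]
This is a nondecreasing $1$-Lipschitz function of $\lambda$. We say that $\rho$ has property $P(K)$ if
\[
\rho(z,w,z')\le\rho[z,z';\mu(w)]+K\eta(w)
\]
for all $z,z'\in c_{00}$ and all light $w$.

\begin{proposition}\label{replace}
The norm $V_0$ has property $P(K)$ for a constant $K$ that depends only on $j$ and on the parameters preceding $\kappa_j$.
\end{proposition}

\begin{proof}
In this proof, $K$ stands for constants of this kind and may change from line to line. The vector $w$ is light, and $W$ is the interval it occupies in $(z,w,z')$.

We will use the following observation twice. Let $|||\cdot|||$ be a lattice norm on finite sequences, and let $\rho_i,\rho\le\|\cdot\|_{\ell^1}$ be subsymmetric seminorms such that $|||(\rho_i(F_ix))_i|||\le\rho(x)$ for all $x$ and all pairwise disjoint intervals $F_i$. If the $E_i$ are pairwise disjoint intervals, at most $d$ of which meet $W$, then
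\begin{equation}\label{mix}
|||(\rho_i[E_iz,E_iz';\mu(E_iw)])_i|||\le\rho[z,z';\mu(w)]+\eta(w).
\end{equation}
Indeed, let $c=(\rho_i(E_iz,E_iz'))_i$. If $E_i$ meets $W$, let $c^i$ be obtained from $c$ by changing the $i$-th entry to $\rho_i(E_iz,v,E_iz')$. Then $|||c|||\le\rho(z,z')$ and $|||c^i|||\le\rho(z,v,z')$. The sequence in (\ref{mix}) is the convex combination that gives weight $\mu(E_iw)$ to $c^i$ and the remaining weight to $c$. Now apply (F4).

\medskip
\noindent\underline{Step 1}. {\em For every $r$, there is $\lambda\in[0,\mu(w)]$ such that}
\begin{equation}\label{penalty}
\Phi^r_j(z,w,z')\le(1-\lambda)\Phi^r_j(z,z')+\lambda+K\gamma_{m-1}^{-r}\eta(w).
\end{equation}

Let $(R_i)$ attain the maximum defining the left hand side, and let $R'_i\subseteq R_i$ be given by Lemma \ref{separate}. Put
\[
t=\frac1d\sum|R_i|,\qquad t'=\frac1d\sum|R'_i|,\qquad\lambda=\kappa\sum_{l\in\cup R'_i}\theta_lV_l(w).
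\]
Then $\lambda\le\mu(w)$ and $\lambda\le t'\nu(w)\le t'/2$. We estimate the contributions of the four terms in Lemma \ref{separate}. The first contributes at most
\[
\frac{1+t-t'}{1+t}\Phi^r_j(z,z')\le(1-t'/2)\Phi^r_j(z,z')\le(1-\lambda)\Phi^r_j(z,z').
\]
(This is the reason for the first factor in the definition of $\langle\cdot\rangle_j$.) By (\ref{slots}) and (F1), the second contributes at most
\[
\gamma_m^{-2r}\lambda\le\lambda+2r\ep_m\gamma_m^{-2r}\mu(w)\le\lambda+r\gamma_m^{-2r}\eta(w).
\]
By (\ref{slots}) again, $\tau^r_R(w)\le\gamma_m^{-2r}\sqrt d\,H_m(w)$ for each $R$. There are at most $d$ sets $R_i$, so
\[
\Bigl(\sum_i\tau^r_{R_i}(w)^2\Bigr)^{1/2}\le\gamma_m^{-2r}\eta(w).
\]
Finally, $(\sum_i\sigma_{R_i}(w)^2)^{1/2}\le B_m(w)\le\eta(w)$. Since $(r+1)^2\gamma_m^{-2r}\le(r+1)^2\gamma_{m-1}^{-r/2}\le K\gamma_{m-1}^{-r}$, we obtain (\ref{penalty}).

\medskip
We now prove the following statements together, by downward induction.
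\begin{enumerate}
\item[$(\mathrm A_l)$] $V_l$ has property $P(K)$ \quad ($0\le l<m$).
\item[$(\mathrm B_i)$] $\Phi^r_i$ has property $P(K\gamma_{m_i-1}^{-r})$ for every $r$ \quad ($1\le i<j$).
\end{enumerate}

\medskip
\noindent\underline{Step 2}. {\em If $(\mathrm A_q)$ holds for $l<q<m$ and $(\mathrm B_i)$ holds for $l<m_i<m$, then $(\mathrm A_l)$ holds.}

We first show that
\begin{equation}\label{Nreplace}
N_l(z,w,z')\le V_l[z,z';\mu(w)]+K\eta(w).
\end{equation}
For the sup norm this follows from (F1). For $B_l$, apply $(\mathrm A_q)$ to the coordinates $q<m$, and remove $w$ from the coordinates $q\ge m$ at a total cost of at most $\theta_mV_m(w)+B_m(w)\le2\eta(w)$. Then use the triangle inequality in $\ell^2$. It remains to consider the terms $\gamma_l^r\Phi^r_i(z,w,z')V_l(v_i)$ of $H_l$. If $i<j$, use $(\mathrm B_i)$ and $\gamma_l\le\gamma_{m_i-1}$. If $i=j$, use (\ref{penalty}) and $V_l(v)\le V_l(z,v,z')$. If $i>j$, Lemma \ref{compare}(b) shows that removing $w$ costs at most $dH_m(w)\le\eta(w)$. This proves (\ref{Nreplace}).

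Now take pairwise disjoint intervals $E_n$ in (\ref{implicit}). Let $E$ be the smallest interval containing all those $E_n$ that lie in $W$. By (F2) and the case $z=z'=0$ of (\ref{Nreplace}),
\[
\Bigl(\sum_{E_n\subseteq W}N_l(E_nw)^{p_l}\Bigr)^{1/p_l}\le\mu(Ew)V_l(v)+K\eta(w),
\]
and $\mu(Ew)V_l(v)=V_l[0,0;\mu(Ew)]$. Replace these $E_n$ by the single interval $E$. At most two other intervals meet $W$, and to them we apply (\ref{Nreplace}). Statement $(\mathrm A_l)$ now follows from (\ref{mix}), with the $\ell^{p_l}$-norm and with $V_l$ for all the seminorms.

\medskip
\noindent\underline{Step 3}. {\em If $(\mathrm A_l)$ holds for $l\in L_i$ and $(\mathrm B_k)$ holds for $i<k<j$, then $(\mathrm B_i)$ holds.}

Write $\gamma=\gamma_{m_i}$. We show by induction on $r$ that all the $\vp^r_R$, $R\subseteq L_i$, have property $P(K_r)$, where
\begin{equation}\label{Kr}
K_0\le K,\qquad K_r\le\max_{r'<r}K_{r'}+Kr\gamma^{-2r}.
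\end{equation}
Then $K_r\le K(r+1)^2\gamma^{-2r}\le K\gamma_{m_i-1}^{-r}$. By the subadditivity of $\langle\cdot\rangle_i$, the seminorm $\Phi^r_i$ has property $P(\sqrt{d_i}K_r)$, which gives $(\mathrm B_i)$.

The case $r=0$ follows from $(\mathrm A_l)$, $l\in R$, and (\ref{mix}), since $d_i\le d$. Let $r\ge1$, let $T$ be of grade $s<r$ and above $m_i$, and put $r'=r-s-1$. We have to estimate $\vp^{r'}_R(T(z,w,z'))$. By (\ref{slots}) and Lemma \ref{compare}(b),
\begin{equation}\label{crude}
\vp^n_R\le\gamma^{-2n}dV_m\qquad\text{for all }n .
\end{equation}
Put $w'=\gamma_m^{3(s+1)}w$. By (\ref{crude}) and (F1), replacing $w$ by $w'$ costs at most
\[
3r\ep_m\vp^r_R(w)\le r\gamma^{-2r}\eta(w).
\]

Call an interval $I_a$ of $T$ {\em special} if it meets $W$ and $k_a\le j$. Call it {\em crossing} if $k_a>j$ and it meets both $W$ and its complement. There are at most $j$ special intervals and at most two crossing ones. Removing $w'$ from a crossing interval with index $k$ costs at most
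\[
\Phi^s_k(w)\vp^{r'}_R(v_k)\le\gamma^{-2r'}\gamma_m^{-s}dH_m(w)\le\gamma^{-2r}\eta(w).
\]
If $I_a$ is special, then by $(\mathrm B_{k_a})$ or (\ref{penalty}), the coefficient of its output is at most
\[
(1-\lambda_a)c_a+\lambda_ac'_a+K\gamma^{-r}\eta(w).
\]
Here $0\le\lambda_a\le\mu(I_aw')$, $c_a=\Phi^s_{k_a}(I_az,I_az')$, and
\[
c'_a=\Phi^s_{k_a}(I_az,v,I_az')\quad\text{if }k_a<j,\qquad c'_a=1\quad\text{if }k_a=j .
\]
Let $b$ be the image under $T$ of the vector $(z,w,z')$ with its coordinates in $W$ set to zero. Let $b_a$ be obtained from $b$ by changing the coefficient $c_a$ to $c'_a$. Let $w_0$ be the part of $w'$ outside the special and crossing intervals, let $\tilde w$ be its image under $T$, and put $\lambda=\sum\lambda_a$. The estimates so far show that
\begin{equation}\label{convex}
\vp^{r'}_R(T(z,w,z'))\le\vp^{r'}_R\Bigl((1-\lambda)b+\tilde w+\sum_a\lambda_ab_a\Bigr)+Kr\gamma^{-2r}\eta(w).
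\end{equation}

Clearly $\vp^{r'}_R(b)\le\vp^r_R(z,z')$. As a string, each $b_a$ is a restriction of the image of $(z,v,z')$ under a substitution of grade $s$ above $m_i$. Indeed, if $k_a<j$, put $v$ into the $a$-th interval. If $k_a=j$, omit that interval and leave $v$ unchanged. Therefore $\vp^{r'}_R(b_a)\le\vp^r_R(z,v,z')$.

The vector $w_0$ is the restriction of $w'$ to at most $j+1$ intervals, $2j+1\le d$, and $\tilde w$ is the image of $w_0$ under a substitution above $m$. So (F3), (F4) and the definition of $w'$ give
\begin{equation}\label{mass}
\lambda+\mu(\tilde w)\le\mu(w),\qquad\nu(\tilde w)\le\nu(w),\qquad\eta(\tilde w)\le\eta(w).
\end{equation}
In particular, $\tilde w/(1-\lambda)$ is light. If $\tilde w\ne0$, no interval of $T$ extends beyond $W$ on both sides. Hence $b+\tilde w=(\tilde z,\tilde w,\tilde z')$, where $b=(\tilde z,\tilde z')$ and $\vp^{r'}_R(\tilde z,v,\tilde z')\le\vp^r_R(z,v,z')$. Applying the inductive hypothesis to $(\tilde z,\tilde w/(1-\lambda),\tilde z')$, we get
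\begin{multline*}
\vp^{r'}_R((1-\lambda)b+\tilde w)\\
\le(1-\lambda-\mu(\tilde w))\vp^r_R(z,z')+\mu(\tilde w)\vp^r_R(z,v,z')+K_{r'}\eta(w).
\end{multline*}
This is trivially true if $\tilde w=0$ as well. Combining it with (\ref{convex}) and (\ref{mass}), we arrive at
\[
\vp^{r'}_R(T(z,w,z'))\le\vp^r_R[z,z';\mu(w)]+(K_{r'}+Kr\gamma^{-2r})\eta(w).
\]
This proves (\ref{Kr}) and completes the induction. Statement $(\mathrm A_0)$ is the proposition.
\end{proof}

\begin{proposition}\label{carrier}
Every block subspace contains a finitely supported vector $y$ such that $\Phi^0_j(y)\ge1/12$ and
\[
\|(z,y,z')\|\le\|(z,v_j,z')\|+2^{-j}/j\qquad\text{for all }z,z'\in c_{00}.
\]
\end{proposition}

\begin{proof}
Use Lemma \ref{exact} to choose successive vectors $w_l$, $l\in L_j$, in the subspace. Put $w=\sum w_l$ and $y=w/(6\kappa d)$. Then $\vp^0_{L_j}(w)\ge\kappa d$, so $\Phi^0_j(y)\ge1/12$. If $l'<l$, then $\theta_lV_l(w_{l'})\le N_{l'}(w_{l'})\le\theta_{l'}$. Hence for $l\in L_j$,
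\[
\theta_lV_l(w)\le1+4d\theta_l+\sum_{l'\in L_j}\theta_{l'}\le2 .
\]
It follows that $y$ is light. Moreover, $V_m(w)\le4d$, $\|w\|_{c_0}\le1$, and
\[
B_m(w)\le2\sqrt d+\sum_{l\in L_j}N_l(w_l)\le3\sqrt d .
\]
By Lemma \ref{compare}(a), $H_m(w_l)\le2H_l(w_l)\le2\theta_l$. Thus $\theta_mV_m(w)\le1$ and $d^{1/\beta}H_m(w)\le1$, by the choice of $\theta_m$. Therefore $\eta(y)\le d^{-\beta/2}/\kappa$, and Proposition \ref{replace} gives
\[
\|(z,y,z')\|\le\|(z,v,z')\|+Kd^{-\beta/2}/\kappa .
\]
The numbers $K$, $\beta$ and $\kappa$ are determined before $d$ is chosen. So the last term is at most $2^{-j}/j$.
\end{proof}

Recall that $X$ is {\em arbitrarily distortable} if for every $\lambda>1$ it has an equivalent norm $|\cdot|$ such that each infinite dimensional subspace contains vectors $x,y$ with $\|x\|=\|y\|=1$ and $|x|>\lambda|y|$.

\begin{theorem}\label{main}
The space $X$ is reflexive, its unit vector basis is $1$-subsymmetric, and the following statements hold.
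\begin{enumerate}
\item There is a constant $C$ such that every block subspace of $X$ is $C$-isomorphic to $X$.
\item Every closed infinite dimensional subspace of $X$ contains a subspace that is isomorphic to $X$ and complemented in $X$.
\item $X$ is arbitrarily distortable and contains no isomorphic copy of $c_0$ or of $\ell^p$, $1\le p<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(u_j)$ be a block sequence in which $u_j$ is a copy of $v_j$, and let $U=[(u_j)]$. Let $Y$ be any block subspace. By Proposition \ref{carrier}, $Y$ contains a block sequence $(y_j)$ in which $y_j$ has the stated properties for the index $j$. Replacing the vectors $y_j$ by $v_j$ one at a time, and using $\|v_j\|_{c_0}\ge1/j$, we obtain
\begin{equation}\label{upper}
\Bigl\|\sum a_jy_j\Bigr\|\le\Bigl\|\sum a_ju_j\Bigr\|+\sum2^{-j}\frac{|a_j|}j\le2\Bigl\|\sum a_ju_j\Bigr\|
\end{equation}
for all $(a_j)\in c_{00}$. Let $I_j$ be the smallest interval containing $\supp y_j$. By the Hahn--Banach theorem, there is a functional $f_j$ with $f_j(y_j)=1$ and $|f_j(x)|\le12\Phi^0_j(I_jx)$ for all $x$. Any finitely many of the intervals $I_j$, with the indices $j$, form a substitution of grade $0$ above $0$. By Lemma \ref{closure}(d),
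\begin{equation}\label{lower}
\Bigl\|\sum f_j(x)u_j\Bigr\|\le12\gamma_0^{-2}\|x\|\le24\|x\|,\qquad x\in c_{00}.
\end{equation}
Thus $(y_j)$ is equivalent to $(u_j)$, and $x\mapsto\sum f_j(x)y_j$ is a projection of norm at most $48$ from $X$ onto $[(y_j)]$. In particular, $Y\simeq U\oplus Z$ for some space $Z$.

Next we show that $U\oplus Y\simeq U$. Let $(x_n)$ be any block sequence, scaled so that $\|x_n\|_{\ell^1}=1$. The nonzero coordinates of $|x_n|$ agree, up to a factor of $2$, with those of $v_j$ for infinitely many $j$. Since the norm is subsymmetric, $(x_n)$ is equivalent to a subsequence of $(u_j)$. Now let $(x_n)$ span $Y$. The basis $u_1,x_1,u_2,x_2,\dots$ of $U\oplus Y$ is equivalent to the block sequence formed by successive copies of these vectors. So it is equivalent to a subsequence of $(u_j)$, and it also has $(u_j)$ as a subsequence. The usual proof of the Cantor--Bernstein theorem splits each of these two unconditional bases into two parts so that corresponding parts are equivalent (compare \cite{W}). Hence $U\oplus Y\simeq U$. Taking $Y=U$ gives $U\oplus U\simeq U$. Therefore
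\[
Y\simeq U\oplus Z\simeq U\oplus U\oplus Z\simeq U\oplus Y\simeq U .
\]
All the constants here are absolute. As $X$ is a block subspace of itself, this proves (1). By the principle of small perturbations, every closed infinite dimensional subspace contains the image of a block subspace under an automorphism of $X$. This gives (2).

Let $l=\max L_j$. Then $\theta_lV_l\le\|\cdot\|\le2V_l$, so $V_l$ is an equivalent norm. By Proposition \ref{pure}, every block subspace contains a vector $x\neq0$ with $V_l(x)\le2\|x\|$. By Lemmas \ref{exact} and \ref{compare}(b), it also contains a vector $w$ with $V_l(w)=1/\theta_l$ and $\|w\|\le4d_j$. Since $d_j\theta_l\le1/j$, the space $X$ is arbitrarily distortable. By James' theorem \cite{J}, it contains neither $c_0$ nor $\ell^1$. As the basis is unconditional, $X$ is reflexive. Finally, the equivalent norms $V_l$ have lower $p_l$-estimates and $p_l\to1$, so $X$ does not contain $\ell^p$ for any $p>1$.
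\end{proof}

For $1\le p<\infty$, let $X^{(p)}$ be the $p$-convexification of $X$, with norm $\|\,|x|^p\|^{1/p}$.

\begin{corollary}
Each space $X^{(p)}$, $1\le p<\infty$, is isomorphic to all of its block subspaces and contains neither $c_0$ nor any $\ell^q$. These spaces are pairwise totally incomparable.
\end{corollary}

\begin{proof}
Let $(x_n)$ be a block sequence in $X^{(p)}$. Choose $(y_j)$ and $(f_j)$ as in the preceding proof for the block subspace $[(|x_n|^p)]$ of $X$. Taking absolute values, we may assume that they are positive. There are $\bar y_j\in[(x_n)]$ with $|\bar y_j|^p=y_j$. Put
\[
\bar f_j(x)=f_j\bigl(\operatorname{sgn}(\bar y_j)|\bar y_j|^{p-1}x\bigr).
\]
Then $\bar f_j(\bar y_j)=1$, and $|\bar f_j(x)|^p\le f_j(|x|^p)$ by H\"older's inequality. So (\ref{upper}) and (\ref{lower}) hold in $X^{(p)}$ for $\bar y_j$, $\bar f_j$ and $u_j^{1/p}$, and the decomposition argument applies as before. A block sequence in $X^{(p)}$ equivalent to the basis of $c_0$ or $\ell^q$ would give one in $X$ equivalent to the basis of $c_0$ or $\ell^{q/p}$. Finally, block sequences in $X^{(p)}$ satisfy an upper $p$-estimate and, up to constants, lower $q$-estimates for all $q>p$. Thus any infinite dimensional subspace of $X^{(p)}$ determines $p$.
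\end{proof}

\noindent{Remark.} The proof of Theorem \ref{main} shows that every normalized block sequence of $(u_j/\|u_j\|)$ is equivalent to a subsequence of $(u_j/\|u_j\|)$. With the basis carried over from $U$, the space $X$ is therefore of Class $1$ in the classification of Schlumprecht \cite{S2} that is discussed at the end of \cite{LT}.

\end{document}
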